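# Householder frames and bi-Lipschitz regularity for varifolds with critical mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Allard's theorem, an integral $n$-varifold with almost Euclidean mass and small mean curvature in $L^q$, $q>n$, is locally a $C^{1,\alpha}$ graph. At the endpoint $q=n$, a bi-Lipschitz parametrization is known for $n=2$. We prove it in every dimension and codimension, by a map of the ambient space whose bi-Lipschitz constant is close to one. A Morrey bound with exponent $q>n-1$ is already sufficient. In particular, the graph of every function in $W^{2,n}(\mathbb R^n)$ is a Lipschitz submanifold. The proof builds an orthonormal frame from Householder reflections, scale by scale, and integrates it up to a uniformly small error.

## 1. Introduction

**1.1. The endpoint of Allard's theorem.** Let $V$ be an integral $n$-varifold in the unit ball of $\mathbb R^N$, with weight $\mu$, support $\Sigma\ni0$, and generalized mean curvature $H$. Suppose that
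$$\mu(B_1)\le(1+\varepsilon)\,\omega_n\quad\text{and}\quad\|H\|_{L^q(\mu)}\le\varepsilon .\tag{1}$$
If $q>n$ and $\varepsilon$ is small, then $\Sigma$ is a $C^{1,1-n/q}$ graph near the origin [All72]. For $q=n$, the curvature bound is scale invariant. The approximating planes may then keep turning as the scale shrinks, so that $\Sigma$ need not be a Lipschitz graph. We ask whether $\Sigma$ is nevertheless bi-Lipschitz equivalent to a disc. The model case is the graph of a function in $W^{2,n}(\mathbb R^n)$.

**1.2. Householder frames.** Our starting point comes from computational micromagnetics. Kraus, Pfeiler, Praetorius, Ruggeri, and Stiftner [KPP+19] use one Householder reflection per node to identify a field of tangent planes with a fixed plane. They control the derivatives of this identification as long as the normal avoids the antipode of a reference axis. This lets them compare a constrained problem with a flat one.

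We use the same device to compare $\Sigma$ with a flat disc. No single axis works here, so we let the plane at each scale serve as the reference for the next one. The product of the resulting reflections is a field $Q$ of orthogonal matrices adapted to $\Sigma$. We then find a map $\Phi$ whose derivative is uniformly close to $Q^T$. This map is almost an isometry and turns $\Sigma$ into a Lipschitz graph.

**1.3. State of the art.** For $n=2$, Toro [Tor94] proved that graphs of $W^{2,2}$ functions have bi-Lipschitz parametrizations. Müller and Šverák [MS95] obtained conformal ones; see also [Hel02]. Bi and Zhou [BZ22] extended the result to varifolds satisfying (1) with $q=n=2$.

In general dimension, flatness at all scales gives bi-Hölder parametrizations [Rei60]. Averaged conditions give $W^{1,p}$ parametrizations for finite $p$ [Sem91, NV17]. Toro [Tor95] and David and Toro [DT12] obtain bi-Lipschitz maps if the squares of the flatness numbers are uniformly summable over the scales, which an $L^n$ curvature bound does not ensure for $n\ge3$. Heinonen and Sullivan [HS02] and Heinonen and Keith [HK11] integrate a coframe, as we do, but require its exterior derivative to be bounded. Recent work on weak immersions in even dimensions [MR25, Lan26] starts from a Lipschitz immersion with second fundamental form in $W^{n/2-1,2}$, a strictly smaller space than $L^n$ for $n\ge4$. To the best of our knowledge, the question from Section 1.1 has remained open for all $n\ge3$, even in the model case.

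**1.4. Contributions.** We answer the question affirmatively for all $2\le n<N$ (Theorem 3) and for $W^{2,n}$ graphs (Corollary 5). The $L^n$ bound can be weakened to a Morrey bound with exponent $q>n-1$, which also goes beyond [BZ22] for $n=2$. Both results rest on a criterion for arbitrary closed sets (Theorem 1), whose hypothesis involves no summation over scales.

Besides [KPP+19], we borrow the following ideas. Frames built scale by scale appear in Tao's work on wave maps [Tao01]. Correcting a $W^{1,n}$ one-form to an exact form by a bounded error is due to Bourgain and Brezis [BB07], and is dual to an inequality for closed curves from [BBM04]. Lemma A.1 is a discrete version of this duality, combined with a curve surgery in the spirit of [HSp24]. Lemma 9 follows Allard's proof of excess decay.

**1.5. Outline.** Section 2 fixes the notation and lists the results that we quote. Section 3 states the criterion, and Section 4 states its consequences under curvature bounds. The proofs of Theorem 1 and Theorem 3 are given in Section 5. Appendix A contains the integration lemma.

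## 2. Preliminaries

**2.1. General notation.** Let $1\le n<N$. We write $B_r(x)$ for open balls in $\mathbb R^N$ and set $B_r:=B_r(0)$. We identify $\mathbb R^n$ with $\mathbb R^n\times\{0\}$ and set $D_r:=B_r\cap\mathbb R^n$ and $\omega_n:=|D_1|$. A *plane* is an $n$-dimensional affine subspace. A *projector* is an orthogonal projection of rank $n$, and $P_0$ is the projector onto $\mathbb R^n$. For matrices, $\|\cdot\|$ is the operator norm and $|\cdot|$ is the Frobenius norm.

A polygonal path is *$\Lambda$-regular*, where $\Lambda\ge1$, if it spends length at most $\Lambda r$ in each ball of radius $r$, counted with multiplicity. Segments are $2$-regular. Generic constants $C$ depend only on $n$, $N$, and the exponents $p,s,q$ below.

**2.2. Flatness numbers.** For a set $\Sigma\subset\mathbb R^N$, $x\in\Sigma$, and $r>0$, define
$$\theta(x,r):=\frac1r\min_{L\text{ plane}}\Big(\sup_{y\in\Sigma\cap B_r(x)}\operatorname{dist}(y,L)+\sup_{y\in L\cap B_r(x)}\operatorname{dist}(y,\Sigma)\Big).$$
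We use Reifenberg's theorem in the following form [DT12, Theorem 1.1].

**(R)** There is $\delta_{\rm R}>0$ with this property. Let $\Sigma$ be closed, let $x\in\Sigma$, and let $\theta(y,t)\le\delta_{\rm R}$ for all $y\in\Sigma\cap B_r(x)$ and $t\le r$. Then there are a plane $L_0\ni x$ and a homeomorphism $g$ of $\mathbb R^N$ with $|g-\mathrm{id}|\le r/1000$ and $g(L_0)\cap B_{r/10}(x)=\Sigma\cap B_{r/10}(x)$.

**2.3. Varifolds.** For an integral $n$-varifold with weight $\mu$, let $T$ be the projector onto the approximate tangent plane, and let $\Theta(x,r):=\mu(B_r(x))/(\omega_nr^n)$. The varifold has generalized mean curvature $H\in L^1_{\rm loc}(\mu)$ if
$$\int\operatorname{div}_TX\,d\mu=-\int H\cdot X\,d\mu\quad\text{for all compactly supported } C^1 \text{ fields }X.\tag{2}$$
It is stationary if $H=0$. We quote three results from [All72, Sim83].

**(V1)** If integral varifolds in a ball have bounded masses and $\int|H|\,d\mu\to0$, then a subsequence converges to a stationary integral varifold.

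**(V2)** For a stationary integral varifold in $B_1$, the ratio $\Theta(0,r)$ is nondecreasing in $r$. If $0$ lies in the support, then $\Theta(0,r)\ge1$. If, in addition, $\Theta(0,1)=1$, the varifold is a plane with multiplicity one.

**(V3)** There are $\delta_{\rm A},c>0$ with this property. Let $y$ lie in the support of a stationary integral varifold in $B_r(y)$ with $\Theta(y,r)\le1+\delta_{\rm A}$. Then, in $B_{cr}(y)$, the varifold is a graph with multiplicity one over its tangent plane at $y$, and its slope at $z$ is at most $C(|z-y|/r)^{1/2}$.

**2.4. Linear algebra.** Let $P,P'$ be projectors with $\|P'-P\|\le1/2$, and let $S:=P+P'-I$. Then $S^2=I-(P'-P)^2$ is positive definite, $SP=P'S$, and $SP'=PS$. Hence,
$$K[P',P]:=S\,(S^2)^{-1/2}$$
is a symmetric orthogonal matrix with $K[P',P]\,P=P'K[P',P]$. For hyperplanes with unit normals $\nu,\nu'$ and $\nu\cdot\nu'>0$, it equals $I-2ww^T$ with $w=(\nu+\nu')/|\nu+\nu'|$. This is the Householder matrix used in [KPP+19].

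Since $K[P,P]=2P-I$, we compose two reflections and set $W[P',P]:=K[P',P]\,(2P-I)$; cf. [DK70]. This orthogonal matrix satisfies
$$WP=P'W,\qquad\|W-I\|\le C\|P'-P\|,\qquad\|\partial W\|\le C(\|\partial P\|+\|\partial P'\|),\tag{3}$$
where $\partial$ is the derivative along any smooth family of such pairs.

For a symmetric matrix $M$ within distance $1/4$ of a projector, let $\Pi(M)$ be its spectral projector for the eigenvalues above $1/2$. The map $\Pi$ is smooth with bounded derivative, and it fixes projectors.

## 3. The flattening problem

The following theorem flattens a set whose non-flat parts are too sparse to fill up a curve. It is proved in Section 5.3.

**Theorem 1.** *Let $1\le p<\infty$ and $0\le s<1$. There are $\varepsilon_0,C>0$, depending only on $n,N,p,s$, such that the following holds for $0<\varepsilon\le\varepsilon_0$. Let $\Sigma\subset\mathbb R^N$ be closed with $0\in\Sigma$. Suppose that*
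$$\sum_{y\in Y}\theta(y,r)^p\le\varepsilon^p\,(R/r)^s\tag{4}$$
*whenever $0<r\le80$, $R\ge r$, and $Y\subset\Sigma\cap\overline B_4$ is an $r$-separated set contained in a ball of radius $R$. Then there is a $(1+C\varepsilon)$-bi-Lipschitz homeomorphism $\Psi$ of $\mathbb R^N$ with*
$$\Psi(0)=0\quad\text{and}\quad\Psi(\Sigma)\cap B_1=D_1 .$$

**Remark 2.** (i) Taking $Y=\{y\}$ and $R=r$ in (4) gives $\theta(y,r)\le\varepsilon$.

(ii) For $s=0$, condition (4) asks for a small $\ell^p$ norm at each single scale, with an arbitrarily large $p$.

(iii) Theorem 1 complements the criterion of [Tor95, DT12] and does not contain it. That criterion allows roughness spread over the whole set. Condition (4) instead allows points at which $\theta(x,r)$ does not tend to zero.

## 4. Critical curvature bounds

**4.1. Varifolds.** Our main result reads as follows. It is proved in Section 5.6.

**Theorem 3.** *Let $2\le n<N$, $n-1<q\le n$, and $0<\eta\le1$. There is $\varepsilon>0$, depending only on $n,N,q,\eta$, such that the following holds. Let $V$ be an integral $n$-varifold in $B_1$ with weight $\mu$, support $\Sigma\ni0$, and generalized mean curvature $H$. Suppose that*
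$$\mu(B_1)\le(1+\varepsilon)\,\omega_n\quad\text{and}\quad\int_{B_r(x)\cap B_1}|H|^q\,d\mu\le\varepsilon^q\,r^{n-q}\quad\text{for all balls }B_r(x).\tag{5}$$
*Then $\mu=\mathcal H^n\llcorner\Sigma$ in $B_{1/2}$, and there is a $(1+\eta)$-bi-Lipschitz homeomorphism $\Psi$ of $\mathbb R^N$ with*
$$\Psi(0)=0\quad\text{and}\quad\Psi(\Sigma)\cap B_\lambda=D_\lambda,\qquad\text{where }\lambda:=10^{-5}.$$

**Remark 4.** For $q=n$, condition (5) is exactly (1). In particular, the support of an integral varifold with $H\in L^n_{\rm loc}(\mu)$ is a Lipschitz submanifold near each point of density one. We do not know whether the restriction $q>n-1$ is optimal.

**4.2. Sobolev graphs.** The next corollary extends Toro's theorem [Tor94] to all dimensions.

**Corollary 5.** *Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be open, and let $\Sigma\subset\mathbb R^{n+1}$ be the graph of the continuous representative of $f\in W^{2,n}_{\rm loc}(\Omega)$. For each $x\in\Sigma$ and $\eta>0$, there are $r>0$ and a $(1+\eta)$-bi-Lipschitz homeomorphism $\Psi$ of $\mathbb R^{n+1}$ with $\Psi(x)=0$ and $\Psi(\Sigma)\cap B_r=D_r$.*

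*Proof.* We may assume that $x=0$. Let $V$ be the multiplicity-one varifold of the graph, and let $\kappa:=\|D^2f\|_{L^n(D_r)}$. Then $\kappa\to0$ as $r\to0$.

If $f$ is smooth, then $|H|\le C|D^2f|(1+|\nabla f|^2)^{-1/2}$. Hence,
$$\Big|\int\operatorname{div}_TX\,d\mu\Big|\le C\kappa\,\|X\|_{L^{n/(n-1)}(\mu)}\quad\text{for all }X\in C^1_c(B_r).$$
Mollifications of $f$ converge uniformly and in $W^{2,n}(D_r)$, so this inequality holds for every $f\in W^{2,n}$. Thus $\|H\|_{L^n(\mu\llcorner B_r)}\le C\kappa$.

Let $\ell$ be the linear function whose gradient is the mean of $\nabla f$ over $D_r$. The inequalities of Poincaré, Sobolev, and Morrey give
$$\sup_{D_r}|f-\ell|\le C\kappa r\quad\text{and}\quad\int_{D_r}|\nabla f-\nabla\ell|\le C\kappa r^n .$$
Over the set $U:=P_0(\Sigma\cap B_r)\subset D_r$, the graph of $\ell$ therefore lies in $B_{(1+C\kappa)r}$. It follows that
$$\mu(B_r)\le\int_U(1+|\nabla\ell|^2)^{1/2}+C\kappa r^n\le(1+C\kappa)\,\omega_nr^n .$$
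For small $r$, Theorem 3 with $q=n$ applies after rescaling. ∎

## 5. Proof of main results

**5.1. Auxiliary frames.** In Sections 5.1–5.3, we assume (4) with small $\varepsilon$. Let $\Sigma_0:=\Sigma\cap\overline B_4$ and $r_j:=8\cdot2^{-j}$. Let $X_j$ be a maximal $r_j$-separated subset of $\Sigma_0$, where $X_0:=\{0\}$.

For $z\in X_j$, set $\theta_{j,z}:=\theta(z,10r_j)$. Let $L_{j,z}$ be a minimizing plane, and let $P_{j,z}$ be the projector onto its direction. After a rotation, $P_{0,0}=P_0$. Define
$$m_j:=\sum_{z\in X_j}\theta_{j,z}\,\mathbf 1_{B_{4r_j}(z)} .$$
These balls have bounded overlap, so that $m_j\le C\varepsilon$.

**Lemma 6.** *There are smooth maps $Q_j:\mathbb R^N\to O(N)$, $j\ge0$, with $Q_0=I$, such that the following assertions (i)–(iii) hold with $P_j:=Q_jP_0Q_j^T$.*

*(i) $\|Q_j-Q_{j-1}\|\le C(m_{j-1}+m_j)$ on $\mathbb R^N$ for all $j\ge1$.*

*(ii) $\|Q_j(x)-Q_j(y)\|\le C\varepsilon|x-y|/r_j$ for all $x,y\in\mathbb R^N$.*

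*(iii) Let $x\in\Sigma_0$. Each $y\in\Sigma$ with $|y-x|\le r_j$ satisfies $|(I-P_j(x))(y-x)|\le C\varepsilon r_j$. Each $v$ in the range of $P_j(x)$ with $|v|\le r_j$ satisfies $\operatorname{dist}(x+v,\Sigma)\le C\varepsilon r_j$.*

*Proof.* The proof has three steps.

**Step 1.** We compare neighboring planes. Let $z\in X_i$ and $z'\in X_j$ with $i\in\{j-1,j\}$, and suppose that $B_{4r_i}(z)$ meets $B_{4r_j}(z')$. The plane $L_{j,z'}$ passes within $10\theta_{j,z'}r_j$ of $z'$. Each point of $L_{j,z'}\cap B_{r_j}(z')$ lies within $10\theta_{j,z'}r_j$ of a point of $\Sigma$. That point belongs to $B_{10r_i}(z)$ and hence lies within $10\theta_{i,z}r_i$ of $L_{i,z}$. Since both planes have dimension $n$, this gives
$$\|P_{i,z}-P_{j,z'}\|\le C(\theta_{i,z}+\theta_{j,z'}).\tag{6}$$

**Step 2.** We construct fields of projectors. Choose $0\le\psi_{j,z}\in C_c^\infty(B_{4r_j}(z))$ with $|\nabla\psi_{j,z}|\le C/r_j$ such that $\chi_j:=\sum_{z\in X_j}\psi_{j,z}\le1$, with equality wherever $\operatorname{dist}(\cdot,\Sigma_0)\le2r_j$. Starting from the constant $P_0$, define
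$$P_j:=\Pi\Big((1-\chi_j)P_{j-1}+\sum_{z\in X_j}\psi_{j,z}P_{j,z}\Big).$$
Outside the support of $\chi_j$, we have $P_j=P_{j-1}$. On the open set $U_j:=\bigcup_{z\in X_j}B_{4r_j}(z)$, we have $\chi_{j-1}=1$ and thus
$$P_{j-1}=\Pi\Big(\sum_{z\in X_{j-1}}\psi_{j-1,z}P_{j-1,z}\Big).$$
This formula does not involve earlier levels, so the constants below do not depend on $j$.

By (6), all projectors that enter the last two formulas at a point $x\in U_j$ are within $C(m_{j-1}(x)+m_j(x))\le C\varepsilon$ of each other. Hence $P_j$ is well defined and smooth. The weights in both formulas sum to one, so we may subtract a fixed one of these projectors before differentiating. We obtain
$$\|P_j-P_{j-1}\|\le C(m_{j-1}+m_j)\quad\text{and}\quad\|\nabla P_{j-1}\|+\|\nabla P_j\|\le C\varepsilon/r_j\quad\text{on }U_j.\tag{7}$$

**Step 3.** Set $W_j:=W[P_j,P_{j-1}]$ and $Q_j:=W_j\cdots W_1$. By (3), $Q_jP_0Q_j^T=P_j$, and $W_j=I$ outside the support of $\chi_j$. Assertion (i) follows from (3) and (7). All factors are orthogonal, so every directional derivative satisfies
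$$\|\partial Q_j\|\le\sum_{i=1}^j\|\partial W_i\|\le C\varepsilon\sum_{i=1}^jr_i^{-1}\le C\varepsilon/r_j .$$
This proves (ii).

Given $x\in\Sigma_0$, choose $z\in X_j$ with $|x-z|<r_j$. Then $\chi_j(x)=1$, and (6) gives $\|P_j(x)-P_{j,z}\|\le C\varepsilon$. Assertion (iii) now follows from $\theta_{j,z}\le\varepsilon$. ∎

**5.2. Oscillation along curves.** For $0<L\le r_0$, let $j(L)$ be the index with $r_{j(L)}/2<L\le r_{j(L)}$. For $L>r_0$, set $j(L):=0$. The frames $Q_J$ need not be uniformly close to a constant. However, they are close to a constant in the mean along every regular path, uniformly in $J$.

**Lemma 7.** *Let $\gamma$ be a $\Lambda$-regular path of length $L$ starting at $x$. Then, for all $J\ge0$,*
$$\int_\gamma\|Q_J-Q_{\min\{J,j(L)\}}(x)\|\,ds\le C\Lambda\varepsilon L .$$

*Proof.* Suppose first that $L\le r_j$ for some $j$, and let $i\ge j$. Let $Y$ be the set of all $z\in X_i$ for which $B_{4r_i}(z)$ meets $\gamma$. The path is covered by $1+L/r_i$ balls of radius $r_i$, so $\#Y\le Cr_j/r_i$. Moreover, $Y$ lies in a ball of radius $10r_j$ and splits into at most $C$ sets that are $10r_i$-separated. Hölder's inequality and (4) yield
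$$\int_\gamma m_i\,ds\le4\Lambda r_i\sum_{z\in Y}\theta_{i,z}\le C\Lambda r_i\Big(\frac{r_j}{r_i}\Big)^{1-1/p}\varepsilon\Big(\frac{r_j}{r_i}\Big)^{s/p}=C\Lambda\varepsilon r_j\,2^{-(i-j)(1-s)/p}.$$
Since $s<1$, we can sum over $i\ge j$. With Lemma 6(i), this gives
$$\int_\gamma\|Q_J-Q_j\|\,ds\le C\Lambda\varepsilon r_j\quad\text{for all }J\ge j.\tag{8}$$

Let $L\le r_0$ and $j=j(L)$. By Lemma 6(ii), $Q_{\min\{J,j\}}$ oscillates by at most $C\varepsilon$ on $\gamma$. Together with (8) and $r_j<2L$, this proves the claim.

If $L>r_0$, cut $\gamma$ into at most $2L/r_0$ pieces of length at most $r_0$. Then apply (8) with $j=0$ to each piece, and recall that $Q_0=I$. ∎

**5.3. Proof of Theorem 1.** We proceed in four steps.

**Step 1.** We integrate the frames. A constant vector field has zero integral along a closed path. Hence Lemma 7 shows that each column of $Q_J$ satisfies the hypothesis of Lemma A.1 with $\kappa=C\varepsilon$. We obtain maps $\Phi_J:\mathbb R^N\to\mathbb R^N$ with $\Phi_J(0)=0$ and
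$$\Big|\Phi_J(y)-\Phi_J(x)-\int_{[x,y]}Q_J^T\,d\xi\Big|\le C\varepsilon|y-x| .$$
These maps are uniformly Lipschitz, so a subsequence converges locally uniformly to some $\Phi$. We apply Lemma 7 to the segment $[x,y]$ and let $J\to\infty$. For all $x\ne y$, this gives
$$|\Phi(y)-\Phi(x)-Q_j(x)^T(y-x)|\le C\varepsilon|y-x|,\qquad\text{where }j=j(|y-x|).\tag{9}$$
Since $Q_j(x)$ is orthogonal, $\Phi$ is $(1+C\varepsilon)$-bi-Lipschitz. Its image is closed, and it is open by invariance of domain. Thus $\Phi$ is a homeomorphism of $\mathbb R^N$.

**Step 2.** We show that $\Phi(\Sigma_0)$ is a Lipschitz graph. Let $x\neq y$ in $\Sigma_0$. Then $|y-x|\le r_0$, so $r_j/2<|y-x|\le r_j$ for $j=j(|y-x|)$. Since $(I-P_0)Q_j^T=Q_j^T(I-P_j)$, estimate (9) and Lemma 6(iii) yield
$$|(I-P_0)(\Phi(y)-\Phi(x))|\le C\varepsilon|\Phi(y)-\Phi(x)| .$$
Hence $\Phi(\Sigma_0)$ is the graph of a $C\varepsilon$-Lipschitz function $g$ over the compact set $Z:=P_0\Phi(\Sigma_0)$. Moreover, $0\in Z$ and $g(0)=0$.

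**Step 3.** We show that $D_1\subset Z$. Suppose that $w\in D_1\setminus Z$. Let $w'=P_0\Phi(x)$, $x\in\Sigma_0$, be a point of $Z$ nearest to $w$. Then $0<t:=|w-w'|\le1$ and $|w'|\le2$, so $|x|\le5/2$.

Let $j=j(t)$. The vector $v:=Q_j(x)(w-w')$ has length $t$ and lies in the range of $P_j(x)$. By Lemma 6(iii), there is $y\in\Sigma$ with $|y-x-v|\le C\varepsilon t$. In particular, $y\in\Sigma_0$, and $j(|y-x|)$ differs from $j$ by at most one. From (9) and Lemma 6(i), we infer that
$$|\Phi(y)-\Phi(x)-(w-w')|\le C\varepsilon t .$$
Thus $|P_0\Phi(y)-w|\le C\varepsilon t<t$, which contradicts the choice of $w'$.

**Step 4.** Extend $g$ to $\mathbb R^n$ with the same Lipschitz constant. Let $\Psi$ be $\Phi$ followed by the shear $(w,w'')\mapsto(w,w''-g(w))$. Then $\Psi$ is a $(1+C\varepsilon)$-bi-Lipschitz homeomorphism with $\Psi(0)=0$ and $\Psi(\Sigma_0)=Z$. Since $\Psi^{-1}(B_1)\subset B_4$, we conclude that $\Psi(\Sigma)\cap B_1=Z\cap B_1=D_1$. ∎

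**5.4. Density and flatness.** In Sections 5.4–5.6, let $V$ satisfy (5). Hölder's inequality gives
$$\alpha(x,r):=r^{1-n}\int_{B_r(x)}|H|\,d\mu\le C\,\Theta(x,r)^{1-1/q}\Big(r^{q-n}\int_{B_r(x)}|H|^q\,d\mu\Big)^{1/q}\le C\varepsilon\,\Theta(x,r)^{1-1/q}.\tag{10}$$
Consider varifolds $V_k$ that satisfy (5) with $\varepsilon_k\to0$. Their *rescalings at $(x_k,r_k)$* are their images under $y\mapsto(y-x_k)/r_k$. By (10) and (V1), rescalings with bounded mass subconverge to a stationary integral varifold.

**Lemma 8.** *Let $0<\delta<1/4$. If $\varepsilon$ is small enough, depending on $\delta$, the following assertions (i)–(iv) hold.*

*(i) $\Theta(x,r)\ge1-\delta$ for all $x\in\Sigma$ with $B_r(x)\subset B_1$.*

*(ii) $\Theta(x,r)\le1+\delta$ for all $x\in B_{1/2}$ and $r\le1/4$. Moreover, $\mu=\mathcal H^n\llcorner\Sigma$ in $B_{1/2}$.*

*(iii) $\theta(x,r)\le\delta$ for all $x\in\Sigma\cap B_{1/2}$ and $r\le1/8$. If $\varepsilon_k\to0$, rescalings at such pairs subconverge in $B_2$ to a plane through $0$ with multiplicity one, and their supports converge locally in the Hausdorff sense.*

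*(iv) Let $x\in\Sigma\cap B_{1/4}$ and $r\le1/8$. If $\Sigma\cap B_{r/2}(x)$ lies within distance $r/1000$ of a plane $L$, then its orthogonal projection onto $L$ covers $L\cap B_{r/20}(x)$.*

*Proof.* **Step 1.** We prove (i). Points of density at least one are dense in $\Sigma$, so it suffices to consider such points. Suppose that (i) fails at such points $x_k$ along a sequence $\varepsilon_k\to0$. Let $r_k>0$ be the infimum of the radii at which it fails. Then $\Theta(x_k,r)\ge1-\delta$ for $r<r_k$, while $\Theta(x_k,r_k)\le1-\delta$. A limit of the rescalings at $(x_k,r_k)$ has $0$ in its support and satisfies $\Theta(0,1)\le1-\delta$. This contradicts (V2).

**Step 2.** We prove (ii). We may assume that $\delta\le\delta_{\rm A}$. By (5), (i), and (V2), every limit of varifolds $V_k$ with $\varepsilon_k\to0$ is a plane with multiplicity one. For small $\varepsilon$, we therefore have $\Theta(x,1/4)\le1+\delta/2$ for all $x\in B_{1/2}$.

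Consider next a stationary integral varifold in $B_1$ with $\Theta(0,1)\le1+\delta/2$, and let $\tau>0$ be small. If its support meets $\overline B_\tau$ in a point $y$, then (V3) applies in $B_{1-\tau}(y)$. Hence its mass in $\overline B_\tau$ is at most $(1+C\tau)\omega_n\tau^n$. Fix $\tau$ with $C\tau\le\delta/4$. By compactness and the monotonicity in (V2), for small $\varepsilon$ the bound $\Theta(x,r)\le1+\delta/2$ implies
$$\Theta(x,\tau r)\le1+\delta/2\quad\text{and}\quad\Theta(x,t)\le1+\delta\quad\text{for all }\tau r\le t\le r .$$
Iteration proves the upper bound.

The integer multiplicity is therefore one almost everywhere in $B_{1/2}$. By (i), every $\mu$-null subset of $\Sigma$ is $\mathcal H^n$-null. Hence $\mu=\mathcal H^n\llcorner\Sigma$ in $B_{1/2}$.

**Step 3.** We prove (iii). Since (i) and (ii) hold for every $\delta$ once $k$ is large, any limit of the rescalings has $\Theta(0,t)=1$ for $t\le2$. By (V2), it is a plane with multiplicity one. By (i), the supports converge locally in the Hausdorff sense. This also gives the bound on $\theta$.

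**Step 4.** We prove (iv). By (iii), we may apply (R) to the closure of $\Sigma$. The resulting map $g$ sends the disc $\Delta:=L_0\cap\overline B_{r/12}(x)$ into $\Sigma\cap B_{r/10}(x)$ and moves points by at most $r/1000$. Thus $\Delta$ lies within $r/500$ of $L$, and the orthogonal projection $\pi$ onto $L$ shrinks distances in $\Delta$ by at most one percent. The linear homotopy from $\pi$ to $\pi\circ g$ keeps $\partial\Delta$ away from $L\cap B_{r/20}(x)$. By degree theory, $\pi\circ g(\Delta)$ contains this set. ∎

**5.5. Excess decay.** Define the height excess by
$$\beta(x,r)^2:=\min_{L\text{ plane}}\;r^{-n-2}\int_{B_r(x)}\operatorname{dist}(y,L)^2\,d\mu(y).$$

**Lemma 9.** *There are $0<\rho\le1/50$ and $C>0$ such that, for small $\varepsilon$, all $x\in\Sigma\cap B_{1/4}$, and all $r\le1/8$,*
$$\beta(x,\rho r)^2\le\tfrac14\,\beta(x,r)^2+C\alpha(x,r),\tag{11}$$
$$\theta(x,r/20)^{n+2}\le C\beta(x,r)^2.\tag{12}$$

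*Proof.* **Step 1.** We prove (12). Let $L$ be a minimizing plane for $\beta(x,r)$. Let $y\in\Sigma\cap B_{r/2}(x)$ and $d:=\operatorname{dist}(y,L)$. Lemma 8(i), applied to the ball of radius $\min\{d,r\}/2$ around $y$, gives
$$\min\{d,r\}^{n+2}\le C\beta(x,r)^2r^{n+2}.$$
By Lemma 8(ii)–(iii), $\beta(x,r)$ is small. Hence $d\le C\beta(x,r)^{2/(n+2)}r\le r/1000$. By Lemma 8(iv), the same bound holds for the distance from any point of $L\cap B_{r/20}(x)$ to $\Sigma$. This proves (12).

**Step 2.** We prove (11) by contradiction. The number $\rho$ is fixed in Step 5, and the constants until then do not depend on it. If (11) fails for every constant, there are rescalings with $\varepsilon_k\to0$ and
$$\beta_k(0,\rho)^2>\tfrac14\beta_k^2+k\,\alpha_k(0,1),\qquad\text{where }\beta_k:=\beta_k(0,1).\tag{13}$$
The left-hand side is at most $\rho^{-n-2}\beta_k^2$. Hence $\beta_k>0$, and $\alpha_k(0,1)\le\beta_k^2$ for large $k$.

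After a rotation, the minimizing plane for $\beta_k$ is $\mathbb R^n+c_k$ with $c_k\perp\mathbb R^n$. Let $h_k(y):=(I-P_0)y-c_k$ be the height over this plane. By Lemma 8(iii),
$$\beta_k\to0,\qquad c_k\to0,\qquad\sup_{\Sigma_k\cap B_1}|h_k|\to0 .$$

Let $\zeta\in C_c^\infty(B_1)$ equal one on $B_{3/4}$, and test (2) with $X=\zeta^2h_k$. We have
$$\operatorname{div}_TX=\tfrac12\zeta^2|T-P_0|^2+2\zeta\,\nabla\zeta\cdot Th_k\quad\text{and}\quad|Th_k|\le|T-P_0|\,|h_k| .$$
Young's inequality therefore gives
$$\int_{B_{3/4}}|T-P_0|^2\,d\mu_k\le C\beta_k^2.\tag{14}$$

**Step 3.** We approximate $\Sigma_k$ by a graph. Let $G_k$ be the set of all $y\in\Sigma_k\cap B_{1/2}$ with
$$\int_{B_t(y)}|T-P_0|^2\,d\mu_k\le\tfrac14\,\omega_nt^n\quad\text{for all }t\le1/4 .$$
Vitali's covering lemma, Lemma 8(ii), and (14) give $\mu_k(B_{1/2}\setminus G_k)\le C\beta_k^2$.

For large $k$, the set $G_k$ is a $1$-Lipschitz graph over a subset of $\mathbb R^n$. Otherwise, there are $y_k,z_k\in G_k$ with $|(I-P_0)(z_k-y_k)|>|P_0(z_k-y_k)|$. Then $|z_k-y_k|\to0$, because the heights tend to zero. By Lemma 8(iii), the rescalings at $(y_k,|z_k-y_k|)$ subconverge to a plane with some projector $P$. The definition of $G_k$ gives $|P-P_0|^2\le1/4$. But this plane contains a unit vector $v$ with $|(I-P_0)v|^2\ge1/2$, which is impossible.

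By Kirszbraun's theorem and truncation, there are $1$-Lipschitz maps $f_k:\mathbb R^n\to(\mathbb R^n)^\perp$ with $\sup|f_k|\to0$ and $h_k=f_k\circ P_0$ on $G_k$. Let $D:=D_{1/25}$. By Lemma 8(iv), $D\setminus P_0G_k$ is covered by the projection of $\Sigma_k\cap B_{1/2}\setminus G_k$. Hence $|D\setminus P_0G_k|\le C\beta_k^2$. At almost every point of $G_k$, we have $|\nabla f_k|\circ P_0\le C|T-P_0|$. With (14), we conclude that
$$\|f_k\|_{H^1(D)}\le C\beta_k.\tag{15}$$
Along a subsequence, $f_k/\beta_k\to u$ weakly in $H^1(D)$ and strongly in $L^2(D)$.

**Step 4.** We show that $u$ is harmonic. Let $\varphi\in C_c^\infty(D)$, and let $e\perp\mathbb R^n$ be a unit vector. Test (2) with $X(y)=\varphi(P_0y)\,e$, cut off in the vertical direction away from $\Sigma_k\cap B_{1/2}$. Then $\operatorname{div}_TX=\nabla\varphi\cdot Te$.

On $G_k$, with $A:=\nabla f_k$, we have $P_0Te=(I+A^TA)^{-1}A^Te$, and the area element is $1+O(|A|^2)$. The exceptional sets from Step 3 have measure at most $C\beta_k^2$. Together with (15) and $\alpha_k(0,1)\le\beta_k^2$, this yields
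$$\Big|\int_D\nabla\varphi\cdot\nabla(f_k\cdot e)\Big|\le C\|\varphi\|_{C^1}\,\beta_k^2 .$$
Dividing by $\beta_k$ and passing to the limit gives $\Delta u=0$.

**Step 5.** Let $\ell$ be the first-order Taylor polynomial of $u$ at $0$. Since $\|u\|_{L^2(D)}\le C$, we have $|u-\ell|\le C\rho^2$ on $D_\rho$. We use the plane $\{h_k=\beta_k\,\ell\circ P_0\}$ as a competitor and split the integral into $G_k$ and its complement. This gives
$$\rho^{n+2}\beta_k(0,\rho)^2\le C\int_{D_\rho}|f_k-\beta_k\ell|^2+C\Big(\sup_{\Sigma_k\cap B_1}|h_k|+\beta_k\Big)^2\beta_k^2\le\big(C\rho^{n+4}+o(1)\big)\beta_k^2 .$$
If $\rho$ is chosen with $C\rho^2<1/4$, this contradicts (13). ∎

**5.6. Proof of Theorem 3.** The statement on $\mu$ is Lemma 8(ii). It remains to verify (4) with $s=n-q<1$. With $\rho$ from Lemma 9, fix $\sigma\ge q$ such that $2^{-\sigma}\rho^{-N}\le1/2$, and set $p:=(n+2)\sigma$. Let $\delta>0$, and let $\varepsilon\le\delta$ be so small that Lemmas 8 and 9 apply.

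**Step 1.** Let $r\le1/160$ and $t_i:=20\rho^{-i}r$. Choose $m\ge0$ with $\rho/8<t_m\le1/8$. For $y\in\Sigma\cap B_{1/4}$, Lemma 8 gives $\beta(y,t_m)^2\le C\delta$. We iterate (11) and use (12) to obtain
$$\theta(y,r)^{n+2}\le C\Big(4^{-m}\delta+\sum_{i=1}^m4^{-i}\alpha(y,t_i)\Big).$$
The sum is at most $\max_i2^{-i}\alpha(y,t_i)$. Therefore,
$$\theta(y,r)^p\le C\Big(2^{-m\sigma}\delta^\sigma+\sum_{i=1}^m2^{-i\sigma}\alpha(y,t_i)^\sigma\Big).\tag{16}$$

**Step 2.** Let $Y\subset\Sigma\cap B_{1/4}$ be $r$-separated and contained in a ball of radius $R\ge r$. Then $\#Y\le Cr^{-N}\le C\rho^{-mN}$. The balls $B_{t_i}(y)$, $y\in Y$, overlap at most $C\rho^{-iN}$ times and lie in a ball of radius $R+t_i$. By (10), Lemma 8(ii), and (5),
$$\sum_{y\in Y}\alpha(y,t_i)^\sigma\le C\varepsilon^{\sigma-q}\,t_i^{q-n}\sum_{y\in Y}\int_{B_{t_i}(y)}|H|^q\,d\mu\le C\varepsilon^\sigma\rho^{-iN}\Big(\frac Rr\Big)^{n-q}.$$
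We sum (16) over $Y$. By the choice of $\sigma$, the resulting series is geometric, and
$$\sum_{y\in Y}\theta(y,r)^p\le C\delta^\sigma\,(R/r)^{n-q}.$$

**Step 3.** Since $4\lambda<1/4$ and $80\lambda\le1/160$, the closure of $\lambda^{-1}\Sigma$ satisfies (4) with $s=n-q$ and with $C\delta^{1/(n+2)}$ in place of $\varepsilon$. Here, $p$ and $C$ do not depend on $\delta$. We choose $\delta$ small in terms of $\eta$, apply Theorem 1, and scale back. ∎

## Appendix A. Auxiliary results

**Lemma A.1.** *Let $\Lambda_N:=4(12\sqrt N+1)$, and let $F:\mathbb R^N\to\mathbb R^N$ be bounded and Lipschitz. Suppose that, for some $\kappa>0$,*
$$\Big|\int_\gamma F\cdot d\xi\Big|\le\kappa\operatorname{length}(\gamma)$$
*for all closed $\Lambda_N$-regular paths $\gamma$. Then there is a Lipschitz function $\phi$ with $\phi(0)=0$ and*
$$\Big|\phi(y)-\phi(x)-\int_{[x,y]}F\cdot d\xi\Big|\le2\sqrt N\,\kappa\,|y-x|\quad\text{for all }x,y\in\mathbb R^N .$$

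*Proof.* Fix $h>0$. We consider walks along the edges of the lattice $h\mathbb Z^N$ and write $d$ for the graph distance.

**Step 1.** We show by induction on $m$ that every closed walk $\Gamma=(x_0,\dots,x_m)$ satisfies
$$\Big|\int_\Gamma F\cdot d\xi\Big|\le2\kappa mh.\tag{17}$$
The case $m=0$ is trivial. Let $m\ge1$. Among all pairs $a<b$ with $b-a\ge3d(x_a,x_b)$, choose one with minimal $b-a$. Such pairs exist, since $(0,m)$ is one. Let $\gamma$ be the part of $\Gamma$ from $x_a$ to $x_b$, and let $\gamma'$ be a shortest walk between these points.

We check that the loop $\gamma-\gamma'$ is $\Lambda_N$-regular. By minimality, each proper subwalk of $\gamma$ has at most three times as many steps as the graph distance of its endpoints. Let $B$ be a ball of radius $r\ge h$. Consider the edges of $\gamma$, other than the last one, that meet $B$. They belong to a proper subwalk whose endpoints are at most $4r$ apart. Hence at most $(12\sqrt N+1)r/h$ edges of $\gamma$ meet $B$, counted with multiplicity. A ball of radius $r<h$ therefore meets at most $12\sqrt N+1$ edges, each in length at most $2r$. The same bounds hold for $\gamma'$, which proves the regularity.

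The loop $\gamma-\gamma'$ has at most $\frac43(b-a)$ steps. Replacing $\gamma$ by $\gamma'$ in $\Gamma$ gives a closed walk with at most $m-\frac23(b-a)$ steps. The hypothesis and the induction assumption yield
$$\Big|\int_\Gamma F\cdot d\xi\Big|\le\tfrac43\kappa(b-a)h+2\kappa\big(m-\tfrac23(b-a)\big)h=2\kappa mh .$$

**Step 2.** For $x\in h\mathbb Z^N$, define
$$\phi_h(x):=\inf\Big\{\int_\gamma F\cdot d\xi+2\kappa\operatorname{length}(\gamma)\ :\ \gamma\text{ is a walk from }0\text{ to }x\Big\}.$$
By (17), the infimum is finite and $\phi_h(0)=0$. Appending one edge to a walk, in either direction, shows that neighbors $x,y$ satisfy
$$\Big|\phi_h(y)-\phi_h(x)-\int_{[x,y]}F\cdot d\xi\Big|\le2\kappa h .$$
Since $F$ is bounded, the functions $\phi_h$ extend to $\mathbb R^N$ with a common Lipschitz constant. Along a sequence $h\to0$, they converge locally uniformly to some $\phi$ with $|\partial_i\phi-F_i|\le2\kappa$ almost everywhere, for each $i$. We mollify $\phi$ and $F$, integrate along $[x,y]$, and pass to the limit to obtain the assertion. ∎
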